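\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{The CAT(0) Boundaries of Knot Groups and Other 3--Manifold Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{Thm1}{Theorem 1}
\newtheorem*{Thm2}{Theorem 2}
\newtheorem*{Thm3}{Theorem 3}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Int}{int}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}

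\begin{document}

\begin{abstract}
C Mooney showed that the group of a connected sum of two torus knots has uncountably many CAT(0) boundaries. We determine exactly which knot groups have more than one boundary. This follows from a classification, up to homeomorphism, of all CAT(0) boundaries of the groups of compact orientable irreducible 3--manifolds with toroidal boundary. The complete invariant is a tree labeled by angles between Seifert fibers. Each of these groups has either one boundary or continuum many.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{CAT(0) $G$--space} is a proper CAT(0) space $X$ on which the group $G$ acts properly and cocompactly by isometries. Its visual boundary $\partial X$, with the cone topology, is called a \textit{boundary of $G$}. The group is \textit{rigid} if all of its boundaries are homeomorphic. Our reference for CAT(0) geometry is \cite{BH}.

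C Croke and B Kleiner \cite{CK} found the first non-rigid group, and J Wilson \cite{Wi} showed that it has uncountably many boundaries. Further examples appear in \cite{Mo2,SS}. Torus knot groups are rigid by work of P\,L Bowers and K Ruane \cite{BR}. Hyperbolic knot groups are rigid by work of C Hruska and Kleiner \cite{HK}, and their boundary is the Sierpi\'nski carpet \cite{Ru}. In contrast, C Mooney \cite{Mo} proved that the group of a connected sum of two non-trivial torus knots has uncountably many boundaries. We settle the question for every knot.

\begin{Thm1}
Let $G$ be the group of a non-trivial knot $\cK$, and let $M_0$ be the piece of the JSJ decomposition of its exterior which contains the boundary torus.
\begin{enumerate}
\item If $M_0$ is Seifert fibered and adjacent to another Seifert fibered piece, then $G$ has continuum many boundaries.
\item Otherwise $G$ is rigid. Its boundary is the Sierpi\'nski carpet if $M_0$ is hyperbolic, the suspension of a Cantor set if $\cK$ is a torus knot, and a third space, independent of $\cK$, in all remaining cases.
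\end{enumerate}
\end{Thm1}

The knots in (1) are the composite knots having a torus knot or a cable knot as a summand, together with the cables of torus, cable and composite knots. Thus the sum of a trefoil and a figure eight knot has a non-rigid group. A Whitehead double of the granny knot has a rigid group, although it contains one of Mooney's groups.

Theorem 1 comes from a classification of the boundaries themselves. Throughout, $M$ is a compact, connected, oriented, irreducible 3--manifold whose boundary is a nonempty union of tori, and $G=\pi_1M$ is not virtually abelian. B Leeb \cite{Le} showed that CAT(0) $G$--spaces exist. Cut $M$ along its canonical tori and Klein bottles into \textit{pieces}, each hyperbolic or Seifert fibered over a hyperbolic orbifold. Let $T$ be the tree dual to the lifted decomposition of the universal cover.

A vertex of $T$ is \textit{free} if its piece meets $\partial M$. A Seifert vertex is \textit{exposed} if a path of Seifert vertices, possibly of length zero, joins it to a free Seifert vertex. An edge is \textit{exposed} if both its endpoints are. Maximal subtrees of exposed vertices are \textit{clusters}, and maximal subtrees of unexposed vertices are \textit{carpet subtrees}.

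Let $X$ be a CAT(0) $G$--space and let $e$ be an exposed edge from $v$ to $w$. Its stabilizer $G_e\cong\Z^2$ translates a flat in $X$, which we orient as the boundary of the piece of $v$. Let $\theta_e\in\R/\pi\Z$ be the angle in this flat from the fiber of $v$ to the fiber of $w$. It is nonzero and does not depend on the direction of $e$.

\begin{definition}
The \textit{angle tree} $\Delta(X)$ is obtained from $T$ by collapsing each carpet subtree to a vertex, which is called free if the subtree contains a free vertex. An \textit{equivalence} of angle trees is a tree isomorphism $e\mapsto e'$ matching exposed vertices with exposed vertices and free vertices with free vertices, together with a sign $\eps(e)=\pm1$ for each edge, such that:
\begin{enumerate}
\item $\theta_{e'}=\eps(e)\theta_e$ for every exposed edge $e$.
\item All edges at a vertex have the same sign, unless that vertex is both exposed and free.
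\end{enumerate}
\end{definition}

\begin{Thm2}
Let $M$ and $M'$ be as above and let $X$ and $X'$ be arbitrary CAT(0) spaces for their fundamental groups. Then $\partial X$ and $\partial X'$ are homeomorphic iff $\Delta(X)$ and $\Delta(X')$ are equivalent.
\end{Thm2}

The flat metrics which CAT(0) $G$--spaces induce on the tori of $M$ form a convex cone $\cQ(M)$, given by explicit linear equations which we recall in Section~\ref{sec:main}.

\begin{Thm3}
If the angle of every exposed edge is constant on $\cQ(M)$, then $G$ is rigid. Otherwise $G$ has continuum many boundaries.
\end{Thm3}

Croke and Kleiner \cite{CK2} showed that for their admissible groups, which include graph manifold groups up to finite index, the \textit{equivariant} type of $\partial X$ records the length spectra of the pieces up to scale. They asked what determines the non-equivariant type. Theorem 2 answers this for graph manifolds with boundary: of the metric, only the angles matter. We do not treat other admissible groups, or manifolds with boundary of higher genus. The closest earlier result on the existence of homeomorphisms is due to Y Qing \cite{Qi}. As reported in \cite{FFH}, she showed that changing edge lengths in the right-angled Croke--Kleiner complex does not change the boundary. C Guilbault and Mooney \cite{GM} showed that all boundaries of an admissible group are cell-like equivalent.

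\section{The Earlier Constructions}

The spaces in \cite{CK,Wi,Mo} are explicit 2--complexes covered by \textit{blocks}, each the product of a tree and a line. A block boundary is the suspension of a Cantor set, and its suspension points are \textit{poles}. In those papers block boundaries are recognized by their local path components. Wilson then recovers the angle by passing repeatedly between two adjacent blocks and studying the order of the resulting points on their common circle.

We must deal with arbitrary $G$--spaces, and we must construct homeomorphisms as well as obstruct them. Theorem 2 is the conjunction of two statements.

\begin{ThmA}
A homeomorphism $\partial X\to\partial X'$ induces an equivalence $\Delta(X)\to\Delta(X')$.
\end{ThmA}

\begin{ThmB}
If $\Delta(X)$ and $\Delta(X')$ are equivalent, then $\partial X$ and $\partial X'$ are homeomorphic.
\end{ThmB}

For Theorem A we replace local path components by Hausdorff limits of arcs which are cut off by pairs of points. We finish with a version of Wilson's argument.

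For Theorem B we use the \textit{templates} of \cite{CK2}, which are unions of planes and strips whose geodesics shadow those of $X$. The key observation is Lemma~\ref{le:slopes}: the way a geodesic turns in a template depends only on an angle and on one further number, the slope of a corner. Homeomorphisms of Cantor sets are flexible enough to match these numbers exactly. The plan of matching two trees of spaces one vertex at a time, without equivariance, is like that of J Behrstock and W Neumann \cite{BN}.

\section{Block Structures and the Sphere at Infinity}

\subsection{Preliminary Definitions}
Until Section~\ref{sec:main} we pass to a finite cover of $M$ in which the decomposition has no Klein bottles and each Seifert piece is the product of an orientable surface and a circle \cite{AFW}. This changes neither $\Delta(X)$ nor $Z=\partial X$. The letter $K$ denotes a constant which may grow from line to line, but is independent of the points, vertices and edges under discussion. \textit{Near} means within distance $K$, and $a\lesssim b$ means $a\le Kb$. A family of sets is \textit{null} if, for each $\delta>0$, only finitely many members have diameter greater than $\delta$.

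Each boundary torus group of $M$ translates a flat in $X$. Join two copies of $X/G$ by flat tubes along the resulting tori \cite[II.11.13]{BH}. The universal cover $\widehat X$ is a CAT(0) space for the group $\widehat G$ of the double of $M$, and it contains $X$ as a convex subspace. Let $W$ be the universal cover of the double and $\Theta:W\to\widehat X$ a continuous equivariant quasi-isometry. We use the following results of M Bestvina \cite[1.4, 1.7, 2.8, 2.9]{Be}; see \cite{GMo} for spaces of infinite dimension.
\begin{itemize}
\item The space $S=\partial\widehat X$, attached by means of $\Theta$, gives a $\mathcal Z$--set compactification of $W$.
\item Since $\widehat G$ is a 3--dimensional Poincar\'e duality group, $S$ is a 2--sphere.
\item Since $G$ has cohomological dimension 2, $\dim Z=1$. In particular $Z$ is nowhere dense in $S$.
\end{itemize}

The lifts to $W$ of the cutting tori of both halves and of $\partial M$ are planes, with dual tree $\widehat T\supset T$. Edges are directed, and $\bar e$ is the reverse of $e$. An edge leaving $T$ is called \textit{free}. Choose equivariantly a flat $F_e=F_{\bar e}$ for each edge group, inside $X$ whenever $e$ meets $T$. These flats form a locally finite family. Give the circle $S_e=\partial F_e$ its angular metric.

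Let $H_e$ be a closed neighborhood, of fixed large radius, of the $\Theta$--image of the half of $W$ into which $e$ points. Then $H_e\cup H_{\bar e}=\widehat X$, and $H_e\cap H_{\bar e}$ contains $F_e$ and lies near it. So every path from $H_{\bar e}$ to $H_e$ passes near $F_e$. Let $D_e\subset S$ be the limit set of $H_e$.

For a Seifert vertex $v\in T$ with fiber $f_v$, the \textit{block} of $v$ is
\[
B_v=\Min f_v=Y_v\times\R\subset X.
\]
The stabilizer $G_v$ is the centralizer of $f_v$, so it acts cocompactly on $B_v$ (see \cite{CK2}). We take the radius above so large that $H_e$ contains the blocks beyond $e$. The free group $G_v/\langle f_v\rangle$ acts geometrically on $Y_v$. Hence $Y_v$ is Gromov hyperbolic and $C_v=\partial Y_v$ is a Cantor set.

The $\R$--direction is \textit{vertical}, and the projection of a set to $Y_v$ is its \textit{shadow}. Given an upward direction, write points of $\partial B_v$ as $(c,p)$, where $c\in C_v$ and $p\in[-1,1]$ is the cosine of the angle from the upper pole. The pair of poles is $P_v$, and the arcs $\{c\}\times[-1,1]$ are \textit{longitudes}.

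If $e$ is an edge at $v$, then $F_e=\ell_e\times\R$, where $\ell_e$ is an axis of a boundary element of the base surface group. Distinct lines $\ell_e$ have disjoint endpoints and uniformly bounded projections to each other. A shortest segment between two of them is a \textit{bridge}. Thinness of triangles gives the following.

\begin{fact}\label{fact:bridge}
Let $[b^-,b]$ be a shortest segment to $\ell_e$ from a set $\ell$, which is either another of these lines or a point of $Y_v$. A geodesic which begins near $\ell\cup[b^-,b]$ and ends near $\ell_e$ passes near $b$.
\end{fact}

\begin{lemma}\label{le:hyp}
Let $e\ne e^*$ be edges leaving a hyperbolic vertex. There is a point of $F_{e^*}$ near which every geodesic from $H_e$ to $H_{e^*}$ passes.
\end{lemma}

\begin{proof}
Remove the interiors of the hyperbolic pieces from the double. Then $\widehat G$ is hyperbolic relative to the groups of the remaining components \cite{Da,BW}. The flats $F_e$ and $F_{e^*}$ lie near distinct peripheral sets $P$ and $P^*$, and our geodesic passes near both. The closest point projection of $P$ to $P^*$ is uniformly bounded, and any geodesic from near $P$ to near $P^*$ passes near this projection \cite{Si}. The projection lies near $F_{e^*}$, because a shortest segment from a point of $P$ to $P^*$ passes near $F_{e^*}$.
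\end{proof}

Thus the circles of two edges leaving $v$ are disjoint if $v$ is hyperbolic, and meet exactly in $P_v$ if $v$ is Seifert. This holds throughout $\widehat T$, since each vertex lies in a copy of $T$.

\subsection{Discs and Carpets}
For a subtree $U\subset T$, possibly a vertex, and for an end $\omega$ of $T$ given by a ray $e_1,e_2,\dots$, put
\[
\Lambda_U=S-\bigcup_{e\text{ leaving }U}\Int D_e,\qquad \Lambda_\omega=\bigcap_kD_{e_k}.
\]
Free edges are included in the union. The \textit{core} of $U$ is $\bigcup_{v\in U}\Lambda_v$.

\begin{lemma}\label{le:discs}\leavevmode
\begin{enumerate}
\item $D_e$ and $D_{\bar e}$ are the two closed discs bounded by $S_e$.
\item $\Lambda_U$ is the limit set of the $\Theta$--image of the pieces of $U$. In particular $\Lambda_T=Z$, and $\Lambda_v=\partial B_v$ for Seifert $v$.
\item The sets $H_e\cup D_e$ form a null family in $\widehat X\cup S$, as $e$ runs over the edges which leave hyperbolic vertices of $T$ and point away from a given vertex.
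\item The sets $\Lambda_\omega$ are disjoint from each other and from all $\Lambda_v$. The set $\Lambda_U$ is the union of the core of $U$ and the $\Lambda_\omega$ for ends $\omega$ of $U$, and the core is dense in it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\zeta\notin S_e$. Along geodesics from a point of $F_e$ the distance to $F_e$ is nondecreasing, and along the ray to $\zeta$ it is unbounded. So $\zeta$ has a neighborhood whose intersection with $\widehat X$ is connected and misses $H_e\cap H_{\bar e}$. Hence $D_e\cap D_{\bar e}=S_e$. These two closed sets cover $S$, and each contains the circle of another edge, so neither equals $S_e$. Now apply the Jordan--Schoenflies theorem.

(2) The limit set is clearly contained in $\Lambda_U$. If a ray starts in the image and gets far from it, then it goes deep into $H_e$ for some $e$ leaving $U$, after passing near $F_e$. By convexity its distance to $F_e$ then increases to infinity, so it ends in $\Int D_e$.

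(3) Take a basepoint in a flat of the given vertex. By Lemma~\ref{le:hyp}, for all but one of these edges the geodesics from the basepoint to $H_e$ pass near a single point of $F_e$. Only finitely many flats meet any ball.

(4) Adjacent blocks have different poles, so no point lies on three consecutive circles along a geodesic in $T$. Hence $\Lambda_\omega=\bigcap\Int D_{e_k}$, which gives disjointness. Given $\zeta\in\Lambda_U$, walk in $U$ along edges with $\zeta\in\Int D_e$. The walk either stops at a vertex $v$ with $\zeta\in\Lambda_v$ or defines an end with $\zeta\in\Lambda_\omega$. Since $\Lambda_\omega$ has empty interior in $S$, each of its points is a limit of points of the circles $S_{e_k}$.
\end{proof}

In particular, a point of $\Lambda_v\cap\Lambda_w$ lies on $S_e$ for every edge $e$ between $v$ and $w$.

\begin{lemma}\label{le:carpet}
Let $V$ be a carpet subtree or a single hyperbolic vertex, with stabilizer $G_V$. Then $\Lambda_V$ is a Sierpi\'nski carpet whose peripheral circles are the $S_e$ with $e$ leaving $V$. For each such $e$, every neighborhood in $S$ of a point of $\Lambda_V$ contains a disc $D_{ge}$ with $g\in G_V$.
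\end{lemma}

\begin{proof}
Every edge leaving $V$ starts at a hyperbolic vertex, so the discs $D_e$ are disjoint and null. As $\Lambda_V$ is nowhere dense, it is a carpet by Whyburn's theorem \cite{Wh}. Points $\zeta$ on no peripheral circle are dense in it. For such a point and for $x\in F_e$, Lemma~\ref{le:discs}(2) gives $g_i\in G_V$ with $g_ix\to\zeta$. No edge occurs infinitely often among the $g_ie$, so $D_{g_ie}\to\zeta$ by Lemma~\ref{le:discs}(3).
\end{proof}

Orient $S_e$ by the orientation of the plane of $e$ as the boundary of its initial piece. We claim that $S$ can be oriented so that every $S_e$ is the oriented boundary of $D_e$. Indeed, the closure of that plane $\Pi$ in $W\cup S$ is a disc bounded by $S_e$. By naturality of Mayer--Vietoris sequences, the two composites of connecting isomorphisms
\[
\check H^1(S_e)\to H^2_c(\Pi)\to H^3_c(W),\qquad \check H^1(S_e)\to\check H^2(S)\to H^3_c(W)
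\]
agree up to a sign independent of $e$. This proves the claim. The \textit{sign} of a homeomorphism $S_e\to S_{e'}$ is its degree. It is unchanged when both edges are reversed.

For Seifert $v$, the position of the longitudes in $S$ gives a $G_v$--invariant cyclic order on $C_v$. A \textit{gap} is a pair of adjacent points. The components of $S-\partial B_v$ are the discs $\Int D_e$ with $e$ leaving $v$, so the gaps are exactly the pairs $\partial\ell_e$. We identify them with these edges. Each $G_v$--orbit of gaps is dense in $C_v$, and collapsing all gaps gives a circle. The orientation of $S_e$ \textit{directs} its gap, from the ascending longitude to the descending one.

\section{Recovering the Angle Tree}

Let $\cA$ be the family of arcs $A\subset Z$ such that, if $Q$ is the pair of endpoints of $A$, then $A-Q$ is a component of $Z-Q$. Let $\cL$ be the closure of $\cA$ in the Hausdorff metric. Both families depend only on the topology of $Z$.

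\begin{lemma}\label{le:arcs}
Each member of $\cA$ is a longitude of a free block. Each longitude of a free block which does not lie over an endpoint of a gap belongs to $\cA$.
\end{lemma}

\begin{proof}
Let $Q$ be a pair of points. Each $\Lambda_w$ is a carpet or the suspension of a Cantor set, so $\Lambda_w-Q$ is connected unless $Q=P_w$. Adjacent sets $\Lambda_w$ share a circle. By Lemma~\ref{le:discs}(4), $Z-Q$ is therefore connected unless $Q=P_v$ for some $v$, which is then unique.

Let $Q=P_v$. The same argument shows that $(Z\cap D_e)-Q$ is connected for each non-free $e$ leaving $v$. This set contains a circle. So a component of $Z-Q$ which is an open arc misses all these sets, and is an open longitude of $B_v$. If $v$ is not free, a separation of $Z-Q$ would divide $C_v$ into two nonempty closed sets without splitting any gap. This is impossible because a circle is connected.

Finally let $v$ be free and $A$ a longitude as in the statement. Free gaps are dense in $C_v$. Given $\zeta\in Z-A$, choose two free gaps which separate $A$ from $\zeta$ in the cyclic order, and join the poles through each of their discs. The resulting Jordan curve meets $Z$ only in $P_v$ and separates $A-P_v$ from $\zeta$.
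\end{proof}

\begin{lemma}\label{le:limits}
Let $U$ be a cluster. A member of $\cL$ which meets the core of $U$ lies in a longitude of a block of $U$. Every longitude of a block of $U$ is a finite union of members of $\cL$.
\end{lemma}

\begin{proof}
Let $A$ be a limit of longitudes of blocks $B_{v_i}$ which meets the core. After passing to a subsequence, the $v_i$ are constant, converge to an end $\omega$, or lie beyond distinct edges $e_i$ leaving one vertex $v$.

In the first case $A$ is a longitude. In the second $A\subset\Lambda_\omega$, which is impossible. In the third $A\subset\limsup D_{e_i}$. Since the discs $D_{e_i}$ have disjoint interiors, this upper limit equals $\limsup S_{e_i}$. Along a further subsequence it is a point if $v$ is hyperbolic and a longitude if $v$ is Seifert. A block outside $U$ is separated from $U$ by a hyperbolic vertex, so its boundary misses the core. This proves the first statement.

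The second holds for free blocks by Lemma~\ref{le:arcs}. Suppose it holds for $w$, and let $e$ join $w$ to $v\in U$. Then $S_e$ is a union of some number $n$ of members of $\cL$. Every longitude of $B_v$ is a Hausdorff limit of $G_v$--translates of $S_e$. As $\cL$ is compact and $G$--invariant, that longitude is also a union of $n$ members.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $h:Z\to Z'$ be a homeomorphism.

\textit{Blocks.} Consider the equivalence relation generated by lying in a common member of $\cL$. By the last two lemmas, the cores of clusters are exactly the classes which contain a member of $\cA$. A point of a core which is not a pole lies on one longitude, or on two which coincide near it in a circle $S_e$. So the poles in a core are exactly the branch points of finite unions of members of $\cL$.

Call an arc in a core a \textit{strand} if it is such a finite union, joins two poles, and contains no other pole. Apart from countably many subarcs of the circles $S_e$, the strands are whole longitudes. Hence two poles belong to the same block iff uncountably many strands join them, and the closure of the union of these strands is the block boundary. Two exposed vertices are adjacent iff their block boundaries share a circle. A block is free iff one of its longitudes is in $\cA$. So $h$ induces a bijection $v\mapsto v'$ of exposed vertices which preserves adjacency and freeness, with $h(\partial B_v)=\partial B_{v'}$ and $h(P_v)=P_{v'}$. Taking closures of cores gives $h(\Lambda_U)=\Lambda_{U'}$ for each cluster.

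\textit{Carpets.} For an edge $e$ from a cluster $U$ to a carpet subtree $V$, put $O_e=Z\cap\Int D_e$. This is the union of the connected set $\Lambda_V-S_e$ with continua which meet it. So the $O_e$ are the components of $Z-\Lambda_U$, and the frontier of $O_e$ is $S_e$. Thus $h$ matches these edges as well.

Two of them, $e\neq e^*$, enter the same $V$ iff $Z-O_{e^*}$ is maximal among the sets of this form contained in $O_e$. Moreover $\Lambda_V$ is the intersection of the closures of the $O_e$ with $e$ entering $V$. So $h$ induces an isomorphism of the trees underlying $\Delta(X)$ and $\Delta(X')$, and $h(\Lambda_V)=\Lambda_{V'}$.

\textit{Signs.} Let $\eps(e)$ be the sign of $h:S_e\to S_{e'}$. A homeomorphism of carpets preserves peripheral circles and extends to the spheres \cite{Wh}. So $V$ is free iff $V'$ is, and $\eps$ is constant at $V$. If $v$ is exposed and not free, the induced homeomorphism $C_v\to C_{v'}$ matches all gaps and descends to a homeomorphism of circles. It therefore preserves or reverses the cyclic order, and $\eps$ is constant at $v$.

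\textit{Angles.} For exposed $v$ let $E^0_v=P_v$. Let $E_v^{n+1}$ be the closure of the union of $E_v^n$ and the sets $E^n_w\cap\partial B_v$, over all exposed neighbors $w$ of $v$. Then $h(E^n_v)=E^n_{v'}$. There are finitely many $G_v$--orbits of gaps and each is dense. By induction, $E^n_v$ therefore consists of all $(c,p)$ with $p$ in some finite set.

Let $e$ be an exposed edge from $v$ to $w$, and let $r_v$ and $r_w$ be the reflections of $S_e$ fixing $P_v$ and $P_w$. The reflection $r_v$ exchanges the $j$th points of $E^n_v$ on the two longitudes of $B_v$ in $S_e$. Hence $hr_v=r_{v'}h$ on $E^n_v\cap S_e$, and likewise for $w$. The nonempty set
\[
E=\bigcup_n(E^n_v\cap S_e)=\bigcup_n(E^n_w\cap S_e)
\]
is invariant under $r_wr_v$, which is rotation by $2\theta_e$. The circle homeomorphisms $hr_wr_vh^{-1}$ and $r_{w'}r_{v'}$ agree on the invariant set $h(E)$, so they have the same rotation number. That is, $2\eps(e)\theta_e=2\theta_{e'}$ modulo $2\pi$.
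\end{proof}

\section{Templates}

Assume that $\Delta(X)$ has an edge, and root $T$ at a free exposed vertex. Edges pointing away from the root point \textit{down}. Fix a cluster $U$ with top vertex $v_0$ and a point $x_0\in B_{v_0}$. Let $\cD$ be the set of down edges of $T$ which start in $U$.

To each $e\in\cD$ starting at $v$ we assign two vertical lines $J_e$ and $L_e$ of $B_v$. If $v\ne v_0$, let $e^-$ be the down edge entering $v$ and $[b^-,b]$ a bridge from $\ell_{e^-}$ to $\ell_e$. Put $L_e=\{b\}\times\R\subset F_e$, and let $J_e\subset F_{e^-}$ be \textit{any} vertical line near $\{b^-\}\times\R$. This freedom will be important. The point $o_e=L_{e^-}\cap J_e$ is the \textit{corner} of $e$. If $v=v_0$, let $J_e$ be the vertical line through $x_0$, and let $L_e$ be the vertical line of $F_e$ closest to it.

The \textit{template} $\cT$ is built from disjoint copies of the planes $F_e$, $e\in\cD$, and of the vertical line through $x_0$. For each $e$ we join $J_e$ to $L_e$ by a flat strip of width $1+d(J_e,L_e)$, respecting heights. The result is CAT(0) by \cite[II.11.1]{BH}. Narrowing each strip by 1 defines a 1--Lipschitz map $\Phi:\cT\to X$.

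A \textit{chain} is the convex union of the strips and planes along a downward path from $v_0$. In both $\cT$ and $X$ we write $|x|=d(x_0,x)$.

\begin{lemma}\label{le:metric}
Let $x$ and $y$ lie in a chain and let $[x,y]$ meet $n$ planes. Then $[\Phi x,\Phi y]$ passes near the images of the lines $L_e$ and $J_e$ separating $x$ from $y$ in that chain, in order. Moreover
\[
d(x,y)\le d(\Phi x,\Phi y)+K(n+1)\quad\text{and}\quad d(x,y)\lesssim d(\Phi x,\Phi y)+1.
\]
\end{lemma}

\begin{proof}
The first points of $[\Phi x,\Phi y]$ in the successive sets $H_e$ lie near the flats $F_e$ and occur in order. Between two of them the geodesic is near a geodesic of a block. Apply Fact~\ref{fact:bridge} to its shadow to find a point near $L_e$. Then apply it to the segment up to that point, reversed, to find an earlier point near $J_e$. The two end segments are treated in the same way.

Joining the corresponding points of $\cT$ gives the first inequality, since $\Phi$ changes distances within a plane or strip by at most 1. The planes in $W$ are uniformly separated, so $n\lesssim d(\Phi x,\Phi y)+1$. This gives the second.
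\end{proof}

\subsection{Shadowing}
The next lemma is a quantitative form of the shadowing theorem of \cite{CK2}. We prove it for our setting.

\begin{lemma}\label{le:shadow}
If $y\in\cT$ and $z\in[x_0,y]$, then $d(\Phi z,[x_0,\Phi y])\lesssim1+|z|^{2/3}$.
\end{lemma}

\begin{proof}
We may assume that $R=|z|$ is large. Parameterize $\gamma=[x_0,y]$ by arc length, and put
\[
g=[x_0,\Phi y],\quad \delta(s)=d(\Phi\gamma(s),g),\quad \lambda=R^{-1/3},\quad m(s)=\lambda\max(s,R).
\]
We may assume $\delta(R)>\lambda R$. Let $[\alpha,\beta]\ni R$ be the maximal interval on which $\delta\ge m$. Since $\delta$ vanishes at both ends of $\gamma$, we have $\delta(\alpha)=\lambda R$ and $\delta(\beta)=\lambda\beta$.

\begin{claim}
If $[s,s']\subset[\alpha,\beta]$ and $s'\le2\max(s,R)$, then $\gamma[s,s']$ meets at most $K/\lambda$ planes.
\end{claim}

Discard the first and last of these planes, and number the others $1,\dots,n$. The geodesic $\gamma$ enters the $k$th at a point $a_k$ of a line $L$ and leaves at a point $a^*_k$ of a line $J$. These lines cross at a corner $o_k$. Let $b_k$ and $b^*_k$ be the points of $g$ near these lines given by Lemma~\ref{le:metric}.

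Only finitely many angles occur between such lines. If two points, one on each line, have distances $t\le t^*$ from the corner and distance $d$ from each other, the law of cosines gives
\begin{equation}\label{eq:cos}
t+t^*\lesssim d\quad\text{and}\quad t\lesssim d-(t^*-t).
\end{equation}
The first inequality shows that $|o_k|\lesssim s'$. Since $g$ starts at $x_0$,
\[
d(b_k,b^*_k)=|b_k^*|-|b_k|\le d(b_k^*,\Phi o_k)-d(b_k,\Phi o_k)+2|o_k|.
\]
By the second inequality in \eqref{eq:cos}, one of $b_k,b_k^*$ is within $K(s'+1)$ of $\Phi o_k$. Hence $|b_k|\lesssim s'+1$. The first inequality also gives
\[
m(s)\le d(\Phi a_k,b_k)\lesssim d(a_k,a_k^*)+d(b_k,b_k^*)+1.
\]
Summing over $k<n$, we get $(n-1)m(s)\lesssim s'+|b_n|+n\lesssim s'+n$. Since $m(s)\ge R^{2/3}$ is large, the claim follows.

Let $r_j=\min(2^jR,\beta)$ for $0\le j\le N$, where $N$ is the first index with $r_N=\beta$. Put $x=\Phi\gamma(\alpha)$, $z_j=\Phi\gamma(r_j)$ and $d_j=d(x,z_j)$. The claim and Lemma~\ref{le:metric} give
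\[
d_j+d(z_j,z_{j+1})\le r_{j+1}-\alpha\le d_{j+1}+K(j+1)/\lambda.
\]
By Euclidean comparison,
\[
\eta_j:=d(z_j,[x,z_{j+1}])\lesssim\bigl((j+1)2^jR/\lambda\bigr)^{1/2}.
\]
The distance to $g$ is convex along $[x,z_{j+1}]$. If $N=1$, this gives $\delta(R)\le\eta_0+2\lambda R$ and we are done. Otherwise $d_j\gtrsim 2^jR$ for $j\ge1$, and convexity gives
\[
\delta(r_j)-\lambda R\le\eta_j+\frac{d_j}{d_{j+1}}\bigl(\delta(r_{j+1})-\lambda R\bigr).
\]
Iterating, and using $d_0\le R$, we obtain
\[
\delta(R)-\lambda R\le\eta_0+R\Bigl(\sum_{j=1}^{N-1}\frac{\eta_j}{d_j}+\frac{\lambda\beta}{d_N}\Bigr)\lesssim(R/\lambda)^{1/2}+\lambda R=2R^{2/3}.\qedhere
\]
\end{proof}

\begin{corollary}\label{co:rays}
Suppose $x_i\in\cT$ and $\Phi x_i\to\zeta\in Z$.
\begin{enumerate}
\item If $y_i\in[x_0,x_i]$ and $|y_i|\to\infty$, then $\Phi y_i\to\zeta$.
\item If $[x_0,x_i]$ converges to a ray $\rho$, then $\Phi\rho(t)\to\zeta$. Distinct rays in one chain give distinct points $\zeta$.
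\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from the lemma because $|y_i|\lesssim|\Phi y_i|+1$. In (2), passing to the limit shows that $\Phi\rho(t)$ is within $o(t)$ of $[x_0,\zeta)$. Suppose $\rho^*$ lies in the same chain and gives the same point. Choose $t^*$ with $|\Phi\rho^*(t^*)|=|\Phi\rho(t)|$. Lemma~\ref{le:metric} gives $d(\rho(t),\rho^*(t^*))=o(t)$. Distinct rays from $x_0$ diverge linearly, so $\rho=\rho^*$.
\end{proof}

\subsection{Slopes}
Choose upward directions in the blocks of $U$. Parameterize $L_e$ by height, and let $\varphi_e$ be the restriction to $L_e$ of the distance from $x_0$ in $\cT$. The derivative $\varphi_e'$ is the \textit{slope} of a point of $L_e$.

\begin{lemma}\label{le:slopes}
The slope is an increasing homeomorphism $L_e\to(-1,1)$. If $x\in\cT$ lies in or below $F_e$, then $[x_0,x]$ meets $L_e$ in one point, whose slope we denote by $p_e(x)$.

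Let $e^*\in\cD$ follow $e$, and let $u$ and $u^*$ be the upward unit vectors of $L_e$ and $J_{e^*}$ in $F_e$. If $x$ lies in or below $F_{e^*}$, then $p_e(x)$ is the point of the interval
\[
I=\bigl\{\langle z,u\rangle\ \big|\ z\in\R^2,\ \|z\|\le1,\ \langle z,u^*\rangle=p_{e^*}(x)\bigr\}
\]
closest to the slope of the corner $o_{e^*}$.
\end{lemma}

\begin{proof}
The function $\varphi_e$ is convex. Suppose the geodesic to height $r$ on $L_e$ enters the last strip at height $t$, and this strip has width $w$. Then a constant plus $\sqrt{w^2+(\,\cdot\,-t)^2}$ touches $\varphi_e$ from above at $r$. So $\varphi_e$ is differentiable, with
\[
\varphi_e'(r)=\frac{r-t}{\sqrt{w^2+(r-t)^2}}\in(-1,1).
\]
The CAT(0) inequality says that $\varphi_e(r)^2-r^2$ is convex, so $\varphi_e$ is not affine on any interval. Also $\varphi_e(r)-|r|$ is bounded. This proves the first statement. A geodesic from $x_0$ cannot run along $L_e$, since the slope there would be $\pm1$.

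For the last statement, measure heights from $o_{e^*}$, and let $w$ be the width of the strip of $e^*$. Suppose $[x_0,x]$ crosses $L_e$, $J_{e^*}$ and $L_{e^*}$ at heights $s$, $t$ and $r$. Then $(s,t)$ minimizes the convex function
\[
\varphi_e(s)+\|tu^*-su\|+\sqrt{w^2+(r-t)^2}.
\]
So the norm has a subgradient $z$ at $tu^*-su$ with $\langle z,u\rangle=p_e(x)$ and $\langle z,u^*\rangle=p_{e^*}(x)$. This vector maximizes $\langle z,tu^*-su\rangle$ over the unit disc. If $s>0$, it follows that $p_e(x)=\min I$, and $p_e(x)>\varphi_e'(0)$. If $s<0$, then $p_e(x)=\max I$ and $p_e(x)<\varphi_e'(0)$. If $s=0$, then $p_e(x)=\varphi_e'(0)\in I$.
\end{proof}

Slopes also give coordinates on $F_e$. Let $y(p)\in L_e$ be the point of slope $p$, and let $z^\pm(p)$ be the two unit vectors with $\langle z^\pm(p),u\rangle=p$. The sign names a side of $L_e$, or equivalently an end of $\ell_e$. By first variation and convexity, the geodesics from $x_0$ which enter $F_e$ at $y(p)$ are exactly those continuing in the directions $z^\pm(p)$. Hence
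\[
(p,r)\longmapsto y(p)+|r|\,z^{\operatorname{sign}r}(p)
\]
is a continuous bijection $(-1,1)\times\R\to F_e$. It is a homeomorphism by invariance of domain.

\subsection{Matched Templates}
\begin{definition}\label{defn:match}
A \textit{matching} of templates $\cT$ and $\cT'$, for clusters $U$ and $U'$, consists of an isomorphism $v\mapsto v'$ of rooted trees $U\to U'$, a compatible bijection $e\mapsto e'$ from $\cD$ to $\cD'$, and homeomorphisms $k_v:C_v\to C_{v'}$, such that:
\begin{enumerate}
\item $k_v$ takes the gap of each $e\in\cD$ at $v$ to the gap of $e'$.
\item The maps $h_v(c,p)=(k_vc,p)$ of adjacent vertices agree on their common circle.
\item Corresponding corners have equal slopes.
\end{enumerate}
\end{definition}

Given a matching, define $\Psi:F_e\to F_{e'}$ to preserve the coordinates $(p,r)$, with the sides of $L_e$ and $L_{e'}$ paired by $k_v$, where $e$ starts at $v$.

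\begin{prop}\label{prop:match}
The maps $h_v$ of a matching extend to a homeomorphism $h_U:\Lambda_U\to\Lambda_{U'}$. If points $x_i$ in planes of $\cT$ satisfy $\Phi x_i\to\zeta\in Z$, then $\Phi'\Psi x_i\to h_U(\zeta)$.
\end{prop}

\begin{proof}
Block boundaries meet only along the circles of the edges between them, so the $h_v$ define a bijection of cores. They restrict to isometries of the circles $S_e$, $e\in\cD$, so the numbers $\langle u,u^*\rangle$ agree in the two templates. Lemma~\ref{le:slopes} and condition (3) now give, by induction up the tree,
\begin{equation}\label{eq:slopes}
p_{e'}(\Psi x)=p_e(x)
\end{equation}
whenever $x$ lies in $F_e$ or in a plane below it.

By local finiteness of the flats, $\Phi x_i$ tends to infinity iff $\Phi'\Psi x_i$ does. Let $\Gamma\subset\Lambda_U\times\Lambda_{U'}$ be the compact set of limits $(\zeta,\zeta')$ at infinity of sequences $(\Phi x_i,\Phi'\Psi x_i)$. It suffices to show that $\Gamma$ is the graph of a bijection extending the $h_v$. Say $x_i\in F_{e_i}$. After passing to a subsequence, one of three cases holds.

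\textit{Case 1: $e_i=e$ is constant.} Let $e$ start at $v$. We may assume that the $x_i$ lie on one side of $L_e$ and that $p_e(x_i)\to p\in[-1,1]$. Then $\zeta=(c,p)$, where $c$ is the end of $\ell_e$ on that side, and likewise $\zeta'=(k_vc,p)$. Every point of $S_e$ arises in this way.

\textit{Case 2: $e_i$ equals or lies below $a_i$, where the $a_i$ are distinct down edges leaving one vertex $v$.} Let $y_i=[x_0,x_i]\cap L_{a_i}$. By \eqref{eq:slopes}, $\Psi y_i\in[x_0',\Psi x_i]$. So Corollary~\ref{co:rays}(1) lets us replace $x_i$ by $y_i$. We may assume that the gaps $a_i$ converge to $c\in C_v$ and the slopes of the $y_i$ converge to $p$.

Write $\Phi y_i=(b_i,s_i)\in Y_v\times\R$, and let $d_i$ be the distance from $b_i$ to a fixed point of $Y_v$. Then $b_i\to c$ and $d_i\to\infty$. Since $v$ is fixed, Lemma~\ref{le:metric} shows that $\varphi_{a_i}(s)-\sqrt{d_i^2+s^2}$ is bounded independently of $i$ and $s$. So the convex functions $\varphi_{a_i}(d_i\sigma)/d_i$ converge to $\sqrt{1+\sigma^2}$. Their derivatives converge too, and uniformly, being monotone with values in $(-1,1)$. Therefore $s_i/\sqrt{d_i^2+s_i^2}\to p$, and $\zeta=(c,p)$. Likewise $\zeta'=(k_vc,p)$.

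\textit{Case 3: the $e_i$ converge to an end $\omega$ of $U$.} Then $\zeta\in\Lambda_\omega$ and $\zeta'\in\Lambda_{\omega'}$. We may assume that $p_e(x_i)$ converges for every $e$ on the ray to $\omega$. The limit lies in $(-1,1)$ by Lemma~\ref{le:slopes}. Indeed, corner slopes lie in $(-1,1)$, and the interval $I$ is not $\{1\}$ or $\{-1\}$ for any value of $p_{e^*}$ in $[-1,1]$.

So $[x_0,x_i]$ and $[x_0',\Psi x_i]$ converge to rays $\rho$ and $\rho'$. By \eqref{eq:slopes} these cross corresponding lines with equal slopes, so each determines the other. By Lemma~\ref{le:discs}(4) and Corollary~\ref{co:rays}(2), $\zeta$ and $\rho$ determine each other, as do $\zeta'$ and $\rho'$. Neither point lies in a core.

Thus both projections of $\Gamma$ are injective. Their images are closed and contain the circles of all edges of $\cD$ and $\cD'$ respectively. These circles have dense unions in $\Lambda_U$ and $\Lambda_{U'}$, so both projections are onto.
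\end{proof}

\section{Constructing Homeomorphisms}

\subsection{Cantor Sets and Carpets}

\begin{lemma}\label{le:cantor}
Let $I$ and $I'$ be Cantor sets in $\R$ whose gaps are colored by the same finite set of colors, each color being dense in both.
\begin{enumerate}
\item There is an increasing homeomorphism $I\to I'$ preserving colors.
\item Suppose one color is called free, and the gaps of the other colors are directed arbitrarily. Then some homeomorphism $I\to I'$ matches the non-free gaps bijectively, preserving colors and directions.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the usual back and forth argument on gaps. For (2) we cut $I$ and $I'$ at finitely many gaps, maintaining a bijection between the resulting intervals and a pairing of the non-free gaps already cut. Each interval will contain at most one endpoint of a paired gap, and corresponding intervals will contain corresponding endpoints.

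Run through the gaps of both sets in turn. If the next uncut gap is free, cut there and at any free gap of the corresponding interval. Otherwise pair it with a gap of the same color in the corresponding interval. Cut at these two gaps and at a free gap on either side of each, and match the inner intervals according to the directions. In both cases the two remaining intervals on each side can be matched so as to respect the old paired endpoint, if there is one. Every gap is eventually cut, so the bijections define the required homeomorphism.
\end{proof}

We use Moore's theorem in the following form \cite[Section 25]{Dv}. Given a null family of disjoint closed discs in the interior of a compact surface $\Sigma$, there is a surjection $\Sigma\to\Sigma$, homotopic to the identity rel boundary, whose nondegenerate point preimages are these discs. The next lemma is a variant of Toru\'nczyk's lemma (see \cite{Ja}), proved by the method of \cite{Wh}.

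\begin{lemma}\label{le:holes}
Let $D$ and $D'$ be oriented closed discs, each containing in its interior a null family of disjoint closed discs, called holes and colored by the same finite set. Let $\Lambda$ and $\Lambda'$ be the complements of the interiors of the holes. Assume that every neighborhood of a point of $\Lambda$ or $\Lambda'$ contains holes of all colors. For each pair of holes of $D$ and $D'$ of the same color, prescribe a homeomorphism of sign $\eps$ between their boundaries. Then every homeomorphism $\partial D\to\partial D'$ of sign $\eps$ extends to a homeomorphism $\Lambda\to\Lambda'$ which matches the boundaries of the holes by prescribed maps.
\end{lemma}

\begin{proof}
Given $\delta>0$, pair off finitely many holes of equal colors, including all those of diameter at least $\delta$ on either side. Removing their interiors leaves surfaces $\Sigma$ and $\Sigma'$. The given boundary maps extend to a homeomorphism $g:\Sigma\to\Sigma'$. Let $\kappa$ and $\kappa'$ collapse the remaining holes as in Moore's theorem.

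Triangulate $\Sigma$ so that the 1--skeleton misses the countably many images of holes under $\kappa$ and $g^{-1}\kappa'$. If the triangulation is fine enough, the preimages of its triangles under these two maps are closed discs of diameter less than $2\delta$. The map $\kappa'^{-1}g\kappa$ identifies their boundaries with sign $\eps$, and each pair satisfies the hypotheses of the lemma. Repeat in each pair with $\delta/2$, and so on. We obtain a bijection between dense subsets of $\Lambda$ and $\Lambda'$ which is uniformly continuous in both directions. It extends to the required homeomorphism.
\end{proof}

The carpets attached to a cluster do not form a null family, so we must control the homeomorphisms between them.

\begin{lemma}\label{le:gates}
Let $e$ lead from a cluster to a carpet subtree $V$. There is a proper surjection $\kappa_e:\Int D_e\to F_e$ whose nondegenerate point preimages are the discs $D_{e^*}$, with $e^*\ne\bar e$ leaving $V$, and such that every ray from $H_{\bar e}$ to $\zeta\in\Int D_e$ passes near $\kappa_e(\zeta)$.
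\end{lemma}

\begin{proof}
Fix $K$ as in Lemma~\ref{le:hyp}. Call $y\in F_e$ a \textit{gate} of $\zeta\in D_e$ if every ray from $H_{\bar e}$ to $\zeta$ meets the closed $K$--ball about $y$. This is a closed, $G_e$--invariant relation. Points of $S_e$ have no gates. If $y$ and $y^*$ are gates of $\zeta$, a Busemann function of $\zeta$ drops by at least $d(y,y^*)-2K$ from each to the other. So $d(y,y^*)\le2K$.

If $\zeta_i\to\zeta$ and gates of the $\zeta_i$ tend to infinity, then $\zeta\in S_e$. By Lemma~\ref{le:hyp} the points of the discs $D_{e^*}$ have gates, and these points are dense in $D_e$. Hence every point of $\Int D_e$ has a gate. Moreover a subset of $\Int D_e$ is relatively compact iff its set of gates is bounded.

It follows that $G_e\cong\Z^2$ acts properly and cocompactly on $\Int D_e$, with quotient a torus. The discs $D_{e^*}$ project to a null family of disjoint discs in this torus. Collapse them by Moore's theorem and identify the result with $F_e/G_e$, respecting fundamental groups. Let $\kappa_e$ be an equivariant lift. It stays a bounded distance from the gates by cocompactness. The bound can be taken independent of $e$, since there are finitely many orbits of edges.
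\end{proof}

\subsection{Proof of Theorem B}
If the angle trees have no edges, then both boundaries are carpets or both are suspensions of Cantor sets. Otherwise root the trees at corresponding free exposed vertices.

The \textit{branch} of a directed edge of an angle tree consists of that edge and everything beyond it, with its labels. For directed edges of either tree and signs $\eta,\eta^*$, write $(e,\eta)\sim(e^*,\eta^*)$ if some equivalence of branches takes $e$ to $e^*$ with sign $\eta\eta^*$. This is an equivalence relation. Since $(e,\eta)\sim(ge,\eta)$ for every group element $g$, it has finitely many classes.

Working down from the roots, we construct a new isomorphism $e\mapsto e'$ of the trees and a map $h$ of the boundaries. For each matched down edge we maintain the following condition.

\smallskip
\noindent$(*)$\quad\textit{The map $h:S_e\to S_{e'}$ is an isometry whose sign $\eps$ satisfies $(e,+)\sim(e',\eps)$. It takes the poles of each exposed endpoint of $e$ to the corresponding poles.}
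\smallskip

\noindent If $e$ is exposed, the first sentence gives $\theta_{e'}=\eps\theta_e$, so the second need only be checked at one endpoint.

\textit{Step 1: Blocks.} Suppose $(*)$ holds for an edge $e$ entering an exposed vertex $w$. Choose upward directions in $B_w$ and $B_{w'}$ so that $h$ matches the upper poles. Then $h|_{S_e}$ is the suspension of a bijection $\partial\ell_e\to\partial\ell_{e'}$. Cut $C_w$ and $C_{w'}$ at these gaps and order them linearly so that this bijection is increasing. We color the remaining gaps as follows.

If $w$ is not free, color a gap $a$ of $C_w$ by the class of $(a,+)$, and a gap $a'$ of $C_{w'}$ by the class of $(a',\eps)$. If $w$ is free, give the free gaps their own color, and color every other gap $a$ by the unordered pair of classes of $(a,\pm)$. Select one class from each such pair, and choose $\eta$ with $(a,\eta)$ in the selected class. Keep or reverse the direction of the gap $a$ according to $\eta$. In both cases $(*)$ shows that the same colors occur at $w$ and $w'$. Each color is dense because orbits of gaps are dense.

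Choose increasing sequences of gaps $(g_j)_{j\in\Z}$ and $(g'_j)_{j\in\Z}$ which converge to the two ends. Take them all of one color, and free if $w$ is free. Apply Lemma~\ref{le:cantor} to the interval between $g_j$ and $g_{j+1}$ and the interval between $g_j'$ and $g'_{j+1}$, using part (2) if $w$ is free and part (1) otherwise. These maps combine to a homeomorphism $k_w:C_w\to C_{w'}$ whose suspension extends $h|_{S_e}$.

Condition $(*)$ holds for the new edges. If $w$ is free this follows from the choice of directions. If not, $k_w$ is monotone and all signs at $w$ equal $\eps$. At the root we use the same coloring, cut at any free gaps, and apply Lemma~\ref{le:cantor}(2) once.

\textit{Step 2: Corners.} When $w$ is not the top of its cluster, we choose the gaps $g_j$ and $g_j'$ more carefully and build the templates at the same time. The slopes on $L_e$ and $L_{e'}$ are already defined. The shadow map $L_e\to\ell_e\subset Y_w$ is an affine bijection. Take the order on $C_w$ whose last point is the end of $\ell_e$ toward which $L_e$ rises. The same then holds in $C_{w'}$, since $h$ matches the upper ends of $L_e$ and $L_{e'}$.

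By Lemma~\ref{le:slopes} there are increasing sequences $y_j\in L_e$ and $y'_j\in L_{e'}$, $j\in\Z$, unbounded in both directions, such that $y_j$ and $y'_j$ have equal slopes and consecutive points of either sequence are at most 1 apart.

The stabilizer of $\ell_e$ translates $\ell_e$. It acts on $C_w-\partial\ell_e$ preserving order, with a compact interval as fundamental domain. The feet on $\ell_e$ of the bridges to the gaps in this interval form a bounded set. We can therefore choose the $g_j$, taking several in one translate of the fundamental domain if necessary, so that every gap $a$ with $g_j\le a<g_{j+1}$ has its foot near the shadow of $y_j$. The constant is uniform because there are finitely many orbits of edges. For each such non-free $a$, let $J_a$ be the vertical line of $B_w$ through $y_j$. Do the same in $B_{w'}$ with the $y_j'$.

The corners of $a$ and $a'$ are then $y_j$ and $y'_j$, which have equal slopes. So by the time a whole cluster $U$ has been treated, we have a matching of templates. Proposition~\ref{prop:match} extends $h$ to $\Lambda_U$ and provides the map $\Psi$.

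\textit{Step 3: Carpets.} Let $e$ be a down edge from $U$ to a carpet subtree $V$, with sign $\eps$. The holes of $D_e$ and $D_{e'}$ are the discs collapsed by $\kappa_e$ and $\kappa_{e'}$. Give the holes of free edges their own color. Color the others by the classes of $(a,+)$ and $(a',\eps)$ as in Step 1. The same colors occur on both sides, and they are dense by Lemma~\ref{le:carpet}. Between circles of the same color prescribe an isometry of sign $\eps$. For non-free edges, choose it to match the poles of the blocks beyond.

Choose a unit square grid in $F_{e'}$ whose lines miss the countably many images of holes under $\Psi\kappa_e$ and $\kappa_{e'}$. The preimages of a square under these two maps are closed discs, whose boundaries are identified by $\kappa_{e'}^{-1}\Psi\kappa_e$. This identification has sign $\eps$, because $\kappa_e$ and $\kappa_{e'}$ extend by the identity to the circles at infinity and $\Psi$ extends by $h|_{S_e}$.

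Apply Lemma~\ref{le:holes} to each pair of discs. We obtain a homeomorphism $h:\Lambda_V-S_e\to\Lambda_{V'}-S_{e'}$, and $(*)$ holds for the down edges of $T$ leaving $V$. This completes the induction.

\textit{Step 4: Continuity.} Call $D_a$ \textit{small} if $a$ is a down edge of $T$ leaving a carpet subtree. Small discs form a null family on both sides, by Lemma~\ref{le:discs}(3). Each point of $Z$ at which $h$ is not yet defined is the intersection of an infinite nested sequence of small discs. Send it to the intersection of the corresponding discs. Now $h:Z\to Z'$ is a bijection taking $Z\cap D_a$ to $Z'\cap D_{a'}$. For $e$ as in Step 3, the use of the grid gives
\begin{equation}\label{eq:grid}
d\bigl(\Psi\kappa_e(\zeta),\kappa_{e'}(h\zeta)\bigr)\le\sqrt2\qquad\text{for all }\zeta\in Z\cap\Int D_e.
\end{equation}

Let $\zeta_i\to\zeta$ in $Z$. It suffices to show that $h\zeta_i\to h\zeta$ along a subsequence. This is clear if there is an infinite nested sequence of small discs each containing infinitely many $\zeta_i$. Otherwise we may assume that all $\zeta_i$ lie in or below one cluster $U$, and that no small disc below $U$ contains infinitely many of them. If infinitely many lie in $\Lambda_U$, we use continuity of $h_U$. So assume $\zeta_i\in\Int D_{e_i}$, where $e_i$ leads down from $U$ to a carpet subtree, and put $x_i=\kappa_{e_i}(\zeta_i)$.

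Suppose $x_i$ tends to infinity in $X$. The ray from $x_0$ to $\zeta_i$ passes near $x_i$, so $x_i\to\zeta$. By Proposition~\ref{prop:match}, $\Psi x_i\to h\zeta$ in $X'\cup Z'$. By \eqref{eq:grid} and Lemma~\ref{le:gates}, the ray from $x'_0$ to $h\zeta_i$ passes near $\Psi x_i$. Hence $h\zeta_i\to h\zeta$.

Suppose instead that the $x_i$ are bounded. We may assume that $e_i=e$ is constant, entering $V$ say, and then $\zeta\in\Int D_e$. If $\zeta_i$ lies in a hole of $D_e$, move it to the boundary of that hole. These moves change $\zeta_i$ and $h\zeta_i$ by amounts tending to zero. Continuity on $\Lambda_V-S_e$ now gives $h\zeta_i\to h\zeta$.

So $h$ is a continuous bijection of compact metric spaces, and hence a homeomorphism.\qed

\section{The Main Theorems}\label{sec:main}

Theorems A and B prove Theorem 2. We now return to the original manifold $M$, without passing to a cover.

\subsection{The Possible Angles}
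We recall the results of Leeb \cite[Sections 2 and 3]{Le}. Any flat metric on the boundary of a hyperbolic piece extends to a nonpositively curved metric with totally geodesic boundary. Now consider a Seifert piece with fiber $f$, and complete $f$ to an oriented basis $f,b_i$ of the homology of each boundary torus. Flat metrics $q_i$ on these tori extend in the same way iff
\begin{equation}\label{eq:leeb}
q_i(f,f)=a\ \text{ is independent of }i,\qquad\text{and}\qquad\sum_iq_i(f,b_i)=\mu a,
\end{equation}
where $\mu$ is a rational number determined by the piece and the bases. Finally, $M$ itself has such a metric.

Let $\cV(M)$ be the vector space of families of symmetric bilinear forms on the first homology of the boundary tori of the pieces which are invariant under the gluing maps and satisfy \eqref{eq:leeb}. The positive definite families form a nonempty open convex cone $\cQ(M)\subset\cV(M)$. By gluing, each is realized by a CAT(0) $G$--space.

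Conversely, translation lengths in any CAT(0) $G$--space define a point of $\cQ(M)$. Indeed, the group of a Seifert piece acts on the $\R$--factor of $\Min f$. Combine this action with a hyperbolic structure on the base orbifold having the appropriate boundary lengths. The result is a nonpositively curved metric on the piece with the given boundary metrics, so \eqref{eq:leeb} holds.

\begin{proof}[Proof of Theorem 3]
Each $\theta_e$ is a continuous function on the connected set $\cQ(M)$. If these functions are constant for all exposed edges, then $\Delta(X)$ is independent of $X$, and $G$ is rigid by Theorem B. Otherwise some $\theta_e$ takes continuum many values. By Theorem A, each homeomorphism type of boundary accounts for only finitely many of them. Since there are only continuum many compact metric spaces up to homeomorphism, $G$ has exactly continuum many boundaries.
\end{proof}

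\subsection{Knot Groups}
We use the standard description of the JSJ decomposition of a knot exterior (see \cite{Bu}). Its dual graph is a tree, and each JSJ torus cuts off the exterior of a non-trivial knot. Each Seifert piece is a torus knot exterior, a cable space or a composing space. On an inner boundary torus, the fiber of a composing space is the meridian of the knot exterior cut off there. The fiber of a cable space has non-integral slope. In neither case is the fiber null-homologous in that exterior.

\begin{proof}[Proof of Theorem 1]
The only free piece is $M_0$. If it is hyperbolic, there are no exposed vertices and the boundary is a carpet by Lemma~\ref{le:carpet}. If $M=M_0$ is Seifert fibered, the boundary is that of a single block. In the remaining case of (2), $\Delta(X)$ is the tree of countably infinite valence in which free exposed vertices alternate with non-free carpet vertices. It has no exposed edges, so it depends on neither $X$ nor $\cK$. Thus (2) follows from Theorem 2.

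For (1), let $M_0,M_1,\dots,M_k$, with $k\ge1$, be a maximal path of Seifert pieces starting at $M_0$. Let $f_i$ be their fibers and put $\Sigma_i=M_{i-1}\cap M_i$. A form $q$ on $\Sigma_i$ is determined by the numbers $a_{i-1}=q(f_{i-1},f_{i-1})$, $a_i=q(f_i,f_i)$ and $c_i=q(f_{i-1},f_i)$.

\begin{claim}
Some element of $\cV(M)$ has $c_1\ne0$.
\end{claim}

Put $c_1=1$ and $a_0=\dots=a_{k-1}=0$, and use the zero form on all tori not mentioned. For $0<i<k$, condition \eqref{eq:leeb} for $M_i$ is a linear relation between $c_i$ and $c_{i+1}$ with nonzero coefficients. These relations determine $c_2,\dots,c_k$.

If $M_k$ is adjacent to a hyperbolic piece, put $a_k=0$ and choose the form on their common torus so that \eqref{eq:leeb} holds for $M_k$. Otherwise $M_k$ is a torus knot exterior, and its condition is $q(f_k,l)=0$, where $l$ is the null-homologous slope. Since $f_{k-1}$ is not parallel to $l$, we have $l=xf_k+yf_{k-1}$ with $x\neq0$. The condition $xa_k+yc_k=0$ can therefore be solved for $a_k$. Finally, choose the form on $\partial M$ so that \eqref{eq:leeb} holds for $M_0$. This proves the claim.

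Since $\cQ(M)$ is open and nonempty, some $q\in\cQ(M)$ has $c_1\ne0$. On each inner torus of $M_0$ choose a linear functional $\psi$ with $\psi(f_0)=1$ which vanishes on the fiber of the adjacent piece, if that piece is Seifert fibered. Add $t\psi^2$ to the form on this torus, where $t\ge0$. The conditions for the adjacent pieces are unaffected. The condition for $M_0$ is restored by changing the metric on $\partial M$. Along this path in $\cQ(M)$, the angle at $\Sigma_1$ satisfies
\[
\cos^2\theta=\frac{c_1^2}{(a_0+t)a_1},
\]
which is not constant. The edges over $\Sigma_1$ are exposed, so Theorem 3 gives (1).
\end{proof}

We close by listing all boundaries of the groups with which the subject began, and by noting that for links adjacent Seifert pieces need not destroy rigidity.

\begin{corollary}\leavevmode
\begin{enumerate}
\item For a connected sum of two non-trivial torus knots, the boundaries correspond bijectively to the one and two element subsets $\{\theta_-,\theta_+\}$ of $(0,\pi/2)$. They do not depend on the torus knots.
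\item Every boundary of the Croke--Kleiner group is homeomorphic to exactly one of the boundaries $\partial X_\theta$, $0<\theta\le\pi/2$, of \cite{CK,Wi}.
\item The link formed by a non-trivial torus knot and a zero-framed parallel copy has a rigid group.
\end{enumerate}
\end{corollary}

\begin{proof}
In a torus knot exterior the only constraint is that the null-homologous slope is perpendicular to the fiber. So the unoriented angle between fiber and meridian can be any number in $(0,\pi/2)$.

In (1), two such pieces are attached to a free composing space, whose fiber is the meridian. After scaling so that the meridians have equal length, the two angles can be chosen independently. Signs may be chosen independently at the torus knot vertices, so the angle tree is classified by $\{\theta_-,\theta_+\}$. The spaces of \cite{Mo} have $\theta_-=\theta_+$.

The group in (2) is that of two copies of the product of a pair of pants and a circle, glued along one torus. All vertices are free and exposed, and there is one orbit of edges. So the angle tree is classified by one unoriented angle.

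In (3) there are two pieces: the torus knot exterior, and a free piece whose fiber is the null-homologous slope. The only angle is always $\pi/2$.
\end{proof}

\end{document}
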